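\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{restated}{Lemma~\ref{lem:main}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Thin groups containing maximal flats}
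\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 22E40; Secondary: 20G30, 20E06}
\keywords{Thin group, arithmetic group, periodic flat, free product}

\begin{abstract}
Prasad and Spatzier asked whether a Zariski-dense discrete subgroup of a simple Lie group of higher rank must be a lattice once it contains a lattice of a maximal flat. We give a criterion that produces counterexamples inside a prescribed arithmetic group. It applies to every lattice in a group not of type $A$, $D$ or $E_6$, to every lattice in $\SO(p,q)$ with $p>q\geq2$, and to some cocompact lattice in each of the other groups. In real rank two it covers all lattices except those of $\SL(3,\R)$ and $\SL(3,\C)$. In many cases, such as $\Sp(4,\Z)$, a single thin subgroup contains the lattices of all periodic flats, up to conjugacy and finite index.
\end{abstract}

\maketitle

\section{Introduction}

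This paper concerns subgroups of a lattice $\Gamma<G$, where $G$ is a connected simple linear Lie group of real rank $r\geq2$. A subgroup of $\Gamma$ is \textit{thin} if it has infinite index and is dense in $G$ for the real Zariski topology; we do not require finite generation. Let $A\cong\R^r$ be the identity component of a maximal $\R$-split torus of $G$, and let $MA$ be its centralizer, with $M$ compact. We call a discrete subgroup $\Lambda\cong\Z^r$ of $G$ \textit{flat} if it is conjugate into $MA$. Such a group acts cocompactly on a maximal flat of the symmetric space. Every lattice has flat subgroups \cite{PRa}.

Some small subgroups cannot lie in any thin group. By work of Oh \cite{Oh} and Benoist--Miquel \cite{BM}, a Zariski-dense discrete subgroup of $G$ that contains a lattice of a non-trivial horospherical subgroup is itself a lattice. Prasad and Spatzier asked whether a lattice of a maximal flat has the same effect; see \cite[Sect.~8]{Fi}. For subgroups of a given $\Gamma$, a positive answer would be a test for finite index that needs only commuting semisimple elements, and so would be available in cocompact lattices too. The case $\Gamma=\SL(3,\Z)$ is closely related to the well-known question of whether this group contains $\Z^2*\Z$ \cite{KDK}.

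Three earlier results are closest to ours. Danciger, Gu\'eritaud and Kassel \cite{DGK2} proved general combination theorems and constructed discrete subgroups $\Z^{d-1}*\Z$ of $\SL(d,\R)$, so one should not expect a positive answer for arbitrary discrete groups. Douba, Kubrak and Tsouvalas \cite{DKT} showed that every lattice of $\SL_3$ over a non-archimedean local field contains $\Z^2*\Z$. In the opposite direction, Dey and Hurtado \cite{DH} proved that a Zariski-dense subgroup of $\SL(3,\Z)$ containing a flat subgroup has full limit set, which rules out the usual ping-pong arguments there.

In a prescribed real lattice one cannot choose the shape of the flat, and its elements may approach the walls of the Weyl chambers in a dense set of ways. We show that this difficulty can be overcome for all lattices in most types of groups.

Call an irreducible real representation $V$ of $G$ \textit{admissible} if it is non-trivial, it carries an invariant non-degenerate symmetric bilinear form $B$, and its highest restricted weight space is a line. Let $X\subset\PP(V)$ be the orbit of that line. We fix a Euclidean norm on $V$ and represent points of $X$ by unit vectors. A point $x\in X$ is \textit{transverse} for a subgroup $\Lambda<G$ if
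\[
\inf_{a\in\Lambda\setminus\{1\}}\frac{|B(x,ax)|}{\|a\|}>0 .
\]
Our criterion is the following form of the ping-pong method of Tits \cite{Ti} and Margulis--Soifer \cite{MS}.

\begin{lemma}\label{lem:main}
Let $\Gamma<G$ be a lattice and $V$ an admissible representation. Let $\Lambda_1,\Lambda_2,\ldots$ be finitely or countably many subgroups of $\Gamma$, each having a transverse point. Then there are $\delta_j\in\Gamma$ and a free group $F<\Gamma$ of finite rank such that $F$ and the groups $\delta_j\Lambda_j\delta_j^{-1}$ generate their free product, and this free product is thin.
\end{lemma}

We find transverse points in three ways: by a sign computation, by a dimension count, and by an arithmetic construction of special flats. The first two apply to every flat subgroup. Below, $F$ always denotes a free group of finite rank.

\begin{theorem}\label{thm:allflats}
Let $G$ be locally isomorphic to a group in Table~\ref{tab}, and let $\Gamma<G$ be any lattice.
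\begin{enumerate}
\item Every flat subgroup of $\Gamma$ has a finite-index subgroup that is the first factor of a thin subgroup $\Z^r*F$ of $\Gamma$.
\item There is a thin subgroup $\Delta<\Gamma$ such that every flat subgroup of $\Gamma$ has a finite-index subgroup that is $\Gamma$-conjugate into $\Delta$.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\caption{The groups of Theorem~\ref{thm:allflats}. Here $n_\alpha=\dim\fg_\alpha+\dim\fg_{2\alpha}$ for a suitable simple restricted root $\alpha$.}\label{tab}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
$G$ & restricted roots & method\\
\hline\hline
$\SO(p,q)$, $p>q\geq2$ & $B_q$ & signs\\ \hline
$G_{2(2)}$ & $G_2$ & signs\\ \hline
$\SU(p,2)$, $p\geq3$ & $BC_2$ & dimension, $n_\alpha=2p-3$\\ \hline
$\Sp(p,2)$, $p\geq2$ & $C_2$ or $BC_2$ & dimension, $n_\alpha=4$\\ \hline
$\SO^*(10)$ & $BC_2$ & dimension, $n_\alpha=4$\\ \hline
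$E_{6(-14)}$ & $BC_2$ & dimension, $n_\alpha=6$\\ \hline
$\SL(3,\mathbb{H})$ & $A_2$ & dimension, $n_\alpha=4$\\ \hline
$E_{6(-26)}$ & $A_2$ & dimension, $n_\alpha=8$\\ \hline
\end{tabular}
\end{table}

Geometrically, part (2) gives one infinite cover of the locally symmetric space to which a finite cover of every compact maximal flat lifts.

The third method gives some flat subgroups, in a larger class of groups. The type of $G$ means the type of its Lie algebra if $G$ is complex, and that of the complexified Lie algebra otherwise.

\begin{theorem}\label{thm:alllattices}
If $G$ has type $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ or $G_2$, then every lattice of $G$ contains a thin subgroup $\Z^r*F$ whose first factor is flat.
\end{theorem}

Table~\ref{tab} contains every simple group of real rank two, up to local isomorphism, except $\SL(3,\R)$ and the three complex ones. Theorem~\ref{thm:alllattices} covers $\Sp(4,\C)$ and $G_2(\C)$. So in rank two the question of Prasad and Spatzier has a negative answer inside every lattice, unless $G$ is locally isomorphic to $\SL(3,\R)$ or $\SL(3,\C)$.

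If we may choose the lattice, there is no restriction on $G$.

\begin{theorem}\label{thm:allgroups}
Every $G$ has a cocompact lattice containing a thin subgroup $\Z^r*F$ whose first factor is a lattice in a conjugate of $A$.
\end{theorem}

We do not settle the question for all lattices of types $A$, $D$ and $E_6$. In particular the case of $\SL(n,\Z)$ stays open. Our examples also leave open Spatzier's conjecture \cite[Conj.~8.2]{Fi}, whose hypothesis on the Prasad--Raghunathan rank is much stronger than the presence of a flat subgroup.

\section{Criterion for proving thinness}

Let $V$ be admissible, with highest restricted weight $\chi$, and let $W$ be the restricted Weyl group. Transversality does not depend on the norm, so we take the weight spaces $V_\mu$ to be orthogonal and $M$ to act by isometries. The form $B$ pairs $V_\mu$ non-degenerately with $V_{-\mu}$ and trivially with the other weight spaces. In particular $B(x,x)=0$ on $X$. All weights lie in the convex hull of $W\chi$. For $\lambda\in W\chi$ the space $V_\lambda=\R v_\lambda$ is a point of $X$, and $-\chi\in W\chi$. Since $X$ is a connected analytic manifold that spans $V$, every hyperplane meets it in a nowhere dense set.

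For $x,y\in X$ define $E_{x,y}\in\End(V)$ by $E_{x,y}(u)=B(y,u)x$. Its adjoint with respect to $B$ is $E_{y,x}$, and
\begin{equation}\label{eq:E}
E_{x,y}\,g\,E_{x',y'}=B(y,gx')E_{x,y'},\qquad gE_{x,y}h^{-1}=E_{gx,hy}\qquad(g,h\in G).
\end{equation}

We use four standard facts about a lattice $\Gamma<G$. It is Zariski-dense, and its finite-index subgroups have finite abelianization \cite{Ma}. All of its orbits in the flag manifold $X$ are dense \cite[Lemma~8.5]{Mo}. Finally, it contains an $\R$-regular element $\gamma$ \cite{PRa}. For this element there are $x^+,x^-\in X$ such that $\gamma^n\to E_{x^+,x^-}$ and $\gamma^{-n}\to E_{x^-,x^+}$ in $\PP(\End V)$ as $n\to\infty$.

\begin{restated}
Let $\Gamma<G$ be a lattice and $V$ an admissible representation. Let $\Lambda_1,\Lambda_2,\ldots$ be finitely or countably many subgroups of $\Gamma$, each having a transverse point. Then there are $\delta_j\in\Gamma$ and a free group $F<\Gamma$ of finite rank such that $F$ and the groups $\delta_j\Lambda_j\delta_j^{-1}$ generate their free product, and this free product is thin.
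\end{restated}

\begin{proof}
\textbf{Conjugating elements.} Let $z,y\in X$ and let $O$ be an open neighbourhood of $E_{z,y}$ in $\PP(\End V)$. We claim that the set $\Gamma_O$ of elements of $\Gamma$ with image in $O$ is Zariski-dense.

By density of orbits and \eqref{eq:E}, there are $\eta,\eta'\in\Gamma$ with $\eta E_{x^+,x^-}\eta'\in O$. Suppose that $\delta\in\Gamma$ satisfies $B(x^-,\delta x^+)\neq0$. By \eqref{eq:E}, $\eta\gamma^n\delta\gamma^n\eta'\in\Gamma_O$ for all $n$ beyond some $n_0$. The Zariski closure of the semigroup $\{\gamma^n:n\geq n_0\}$ is a group, so it contains $1$. Hence $\eta\delta\eta'$ lies in the Zariski closure of $\Gamma_O$. Such $\delta$ are Zariski-dense, and the claim follows.

\textbf{Ping-pong.} Choose $y\in X$ with $B(y,x^+)B(y,x^-)\neq0$. Then $|B(y,\gamma^ny)|/\|\gamma^n\|$ has positive limits as $n\to\pm\infty$, so $y$ is transverse for $\langle\gamma^N\rangle$ if $N$ is large. Put $d=\dim G$ copies of $\langle\gamma^N\rangle$ at the start of the list of the $\Lambda_j$, and renumber. Their conjugates will generate $F$. Let $y_j$ be transverse for $\Lambda_j$.

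Fix $z_\infty\in X$. Choose inductively points $z_j\to z_\infty$ of $X$ such that $B(z_j,z_\infty)\neq0$ and $B(z_j,z_i)\neq0$ for $i<j$. These points are distinct, and $\inf_{j\neq i}|B(z_i,z_j)|>0$ for each $i$. We can therefore choose pairwise disjoint closed balls $U_i\subset\PP(V)$ centred at $z_i$, with radii tending to zero, such that $z_\infty\notin U_i$ and $U_i$ misses the hyperplane $z_j^\perp$ for every $j\neq i$. Then
\[
C_j=\{z_\infty\}\cup\bigcup_{i\neq j}U_i
\]
is compact and disjoint from $z_j^\perp$.

Suppose that $\delta\in\Gamma$ acts as a multiple of $E_{z_j,y_j}+R$, where $\|R\|\leq\epsilon\leq1$. Since $\delta^{-1}$ is the adjoint of $\delta$, formula \eqref{eq:E} shows that $\delta a\delta^{-1}$ is a multiple of
\[
B(y_j,ay_j)E_{z_j,z_j}+O(\epsilon\|a\|).
\]
For $a\in\Lambda_j\setminus\{1\}$ this is a multiple of $E_{z_j,z_j}+O(\epsilon)$ by transversality, with an implied constant independent of $a$. So there is a neighbourhood $O_j$ of $E_{z_j,y_j}$ such that, for all $\delta_j\in\Gamma_{O_j}$, every non-trivial element of $\delta_j\Lambda_j\delta_j^{-1}$ maps $C_j$ into $U_j$. A non-empty reduced word in these groups then sends $z_\infty$ into one of the $U_j$. It is therefore non-trivial, and the groups generate their free product $\Delta$.

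\textbf{Thinness.} Let $\mathfrak t\neq0$ be the Lie algebra of the Zariski closure of $\langle\gamma^N\rangle$. The Lie algebra $\fg$ of $G$ is simple and $\Gamma_{O_j}$ is Zariski-dense, so no proper subspace of $\fg$ contains $\Ad(\delta)\mathfrak t$ for all $\delta\in\Gamma_{O_j}$. We can thus choose $\delta_1,\ldots,\delta_d$ one after another so that the spaces $\Ad(\delta_j)\mathfrak t$ span $\fg$. Then $\Delta$ is Zariski-dense. It maps onto $\Z$, so it has infinite index in $\Gamma$.
\end{proof}

\section{Application of the thinness criterion}

In proving the theorems we may replace $\Gamma$ by a torsion-free subgroup of finite index, and hence $G$ by any locally isomorphic linear group. If $\Lambda$ is flat, then after a conjugation in $G$ and passage to finite index we may assume that $\Lambda<TA$ for a torus $T<M$. Write $\fa$ for the Lie algebra of $A$.

For a closed subgroup $\Lambda<MA$, let $\partial\Lambda\subset\End(V)$ be the set of limits of sequences $a_n/\|a_n\|$ with $a_n\to\infty$ in $\Lambda$. If $\Lambda$ is flat, it is enough to find $x\in X$ such that
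\begin{equation}\label{eq:goal}
B(x,cx)\neq0\qquad\text{for all }c\in\partial\Lambda .
\end{equation}
Indeed, by compactness $|B(x,ax)|/\|a\|$ is then bounded away from zero outside a finite subset of $\Lambda$. Some finite-index subgroup of $\Lambda\cong\Z^r$ meets this subset only in the identity, and $x$ is transverse for that subgroup.

We attach an admissible representation to each dominant restricted root $\beta$. Let $\fu=\bigoplus_{\langle\nu,\beta\rangle>0}\fg_\nu$ and $\ell=\dim\fu$, and let $V(\beta)$ be the span of the $G$-orbit of the line $\bigwedge^\ell\fu$ in $\bigwedge^\ell\fg$. This line has weight
\[
\chi=\sum_{\langle\nu,\beta\rangle>0}(\dim\fg_\nu)\,\nu .
\]
It is the whole $\chi$-weight space of $\bigwedge^\ell\fg$, and it is fixed by a minimal parabolic subgroup. By complete reducibility, $V(\beta)$ is irreducible with highest weight $\chi$. The reflection $s_\beta$ takes $\fu$ to the opposite subalgebra, so the form induced by the Killing form is non-zero on $V(\beta)$, hence non-degenerate. Thus $V(\beta)$ is admissible. The isometry $-s_\beta$ preserves the roots and their multiplicities and fixes $\beta$, so it fixes $\chi$. Therefore $\chi$ is a positive multiple of $\beta$.

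Consider an element $c=\lim a_n/\|a_n\|$ of $\partial(MA)$, where $a_n=m_n\exp H_n$ with $m_n\in M$ and $H_n\in\fa$. After passing to a subsequence, $H_n/|H_n|$ tends to some $H$, and the maximum of $\mu(H_n)$ over the weights $\mu$ is attained at a fixed $\lambda\in W\chi$. Then $c$ preserves each weight space and acts by $\pm1$ on $V_\lambda$. If $c$ is non-zero on $V_\mu$, then $(\lambda-\mu)(H_n)$ is bounded. Consequently
\begin{equation}\label{eq:support}
c|_{V_\mu}\neq0\quad\Longrightarrow\quad\mu(H)=\lambda(H)=\max_{\mu'}\mu'(H)>0 .
\end{equation}

\begin{lemma}\label{lem:single}
Let $V=V(\beta)$ and $c\in\partial(MA)$. Then $B(x,cx)\neq0$ for almost every $x\in X$.
\end{lemma}

\begin{proof}
By analyticity it suffices to find one such $x$. Let $\lambda$ and $H$ be as above. The weight $\lambda$ is a positive multiple of a root $\nu$, and $\nu(H)>0$. Take an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in\fg_\nu$, $h\in\fa$ and $f\in\fg_{-\nu}$. Then $ev_\lambda=0$. With $n=2\langle\lambda,\nu\rangle/\langle\nu,\nu\rangle$, the vector
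\[
x=\exp(f)v_\lambda=\sum_{k=0}^n\frac{f^kv_\lambda}{k!}
\]
spans a point of $X$, and $f^nv_\lambda$ is a non-zero vector of weight $\lambda-n\nu=-\lambda$. By \eqref{eq:support}, $c$ kills all the terms with $k\geq1$. Hence $B(x,cx)=\pm B(f^nv_\lambda,v_\lambda)/n!\neq0$.
\end{proof}

This already gives \eqref{eq:goal} when $\partial\Lambda$ is countable. The next lemma is a real counterpart of the discreteness of the valuation in the setting of \cite{DKT}.

\begin{lemma}\label{lem:countable}
Let $k=\R$, or let $G$ be complex and $k=\C$. Let $\Lambda<MA$ be flat. Suppose that there is $\varepsilon\in k$ with $|\varepsilon|>1$ such that all eigenvalues of $\Ad(\Lambda)$ on the $k$-vector space $\fg$ are integral powers of $\varepsilon$. Then \eqref{eq:goal} holds in $V(\beta)$ for almost every $x$.
\end{lemma}

\begin{proof}
A group of diagonal matrices with entries in $\varepsilon^\Z$ has countable closure in projective space: after division by the largest entry, all entries lie in the countable compact set $\{0,1,\varepsilon^{-1},\varepsilon^{-2},\ldots\}$. For $k=\R$ this applies to the action of $\Lambda$ on $V(\beta)$. For $k=\C$ we have $V(\beta)\otimes\C\cong V'\otimes\overline{V'}$, where $V'$ is defined like $V(\beta)$ using exterior powers over $\C$. The remark applies to $V'$, and $c\mapsto c\otimes\bar c$ is continuous on $\PP(\End V')$. In both cases $\partial\Lambda$ is countable, and we conclude by Lemma~\ref{lem:single}.
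\end{proof}

For a general flat subgroup, $\partial\Lambda$ contains continuous families. In rank two we can avoid them when a root multiplicity is large enough.

\begin{lemma}\label{lem:ranktwo}
Suppose that $r=2$ and that $n_\alpha\geq3$ for some simple restricted root $\alpha$. Then there are an admissible representation and a point $x\in X$ such that $B(x,cx)\neq0$ for all $c\in\partial(TA)$.
\end{lemma}

\begin{proof}
If the root system is $A_2$, let $\beta$ be the highest root. Otherwise let $\beta$ be a dominant root orthogonal to the simple root different from $\alpha$. Take $V=V(\beta)$. In both cases, each edge of the convex polygon with vertex set $W\chi$ is parallel to a root in $W\alpha$.

For a face $\Phi$ of this polygon, let $\pi_\Phi$ be the projection onto $\bigoplus_{\mu\in\Phi}V_\mu$. It belongs to $\partial A$. Let $c\in\partial(TA)$, with $H_n$ and $H$ as above. If $c$ is non-zero on just one weight space, then $c=\pm\pi_\lambda$ for a vertex $\lambda$. These finitely many $c$ are covered by Lemma~\ref{lem:single}. Otherwise \eqref{eq:support} shows that $H$ attains its maximum along an edge $\Phi$, and the roots parallel to $\Phi$ are bounded on the sequence $H_n$. Then $c$ is a multiple of $\pi_\Phi g$ for some $g\in TA$. So it remains to show, for a fixed edge $\Phi$, that almost every $x$ satisfies
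\begin{equation}\label{eq:edge}
B(x,\pi_\Phi gx)=B(\pi_{-\Phi}x,\,g\pi_\Phi x)\neq0\qquad\text{for all }g\in TA .
\end{equation}

Replacing $\alpha$ by a conjugate, we may assume that $\Phi$ has endpoints $\lambda$ and $\lambda'=s_\alpha\lambda$, with $\langle\lambda,\alpha\rangle>0$. Let $L$ be the centralizer of $H$ in $G$, and put
\[
N_\alpha=\exp(\fg_\alpha\oplus\fg_{2\alpha}),\qquad Q=MAN_\alpha,\qquad S=L/Q .
\]
The Bruhat decomposition $L=Q\sqcup N_\alpha s_\alpha Q$ shows that $L$ is doubly transitive on $S$. The group $Q$ is the stabilizer in $L$ of each of the lines $V_\lambda$ and $V_{-\lambda'}$, so the $L$-orbits of both lines are identified with $S$. Since $B(v_{-\lambda'},v_\lambda)=0$ and $B(v_{-\lambda'},v_{\lambda'})\neq0$, we have for $l,l'\in L$
\begin{equation}\label{eq:opposite}
B(lv_{-\lambda'},l'v_\lambda)=0\quad\Longleftrightarrow\quad lQ=l'Q .
\end{equation}

Let $N^+$ and $N^-$ be the unipotent groups given by the roots that are positive, respectively negative, on $H$. The set $N^-LN^+$ is open and of full measure in $G$. The group $N^+$ fixes $v_\lambda$, and $\pi_\Phi(nlv_\lambda)=lv_\lambda$ for $n\in N^-$ and $l\in L$. Hence, on an $L$-invariant open subset of $X$ of full measure, $x\mapsto[\pi_\Phi x]$ is a smooth $L$-equivariant map $p_+$ with values in $S$. In the same way $\pi_{-\Phi}$ defines a map $p_-$. By \eqref{eq:opposite}, condition \eqref{eq:edge} fails exactly when $(p_+(x),p_-(x))$ lies in
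\[
Z=\{(s,gs):s\in S,\ g\in TA\}.
\]

Lemma~\ref{lem:single}, applied to $\pi_\Phi$, shows that $p_+\neq p_-$ on an open set of full measure. There $(p_+,p_-)$ is an equivariant map to a single open $L$-orbit in $S\times S$, so it is a submersion. It therefore suffices to prove that $Z$ is a null set. By Fubini's theorem, this follows if every $TA$-orbit in $S$ is null.

The complement of a point in $S$ is $\fg_\alpha\oplus\fg_{2\alpha}$, on which $TA$ acts by the adjoint action. If $\fg_{2\alpha}\neq0$, this action preserves the non-constant rational function $(u,w)\mapsto|w|^2/|u|^4$, and so its orbits are null. If $\fg_{2\alpha}=0$, then $A$ acts by scalars and $T$ acts through a torus of $\SO(n_\alpha)$. The orbits then have dimension at most $1+\lfloor n_\alpha/2\rfloor<n_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allflats}]
We show that, in one admissible representation, every flat subgroup has a finite-index subgroup with a transverse point. For the last six rows of Table~\ref{tab} this follows from Lemma~\ref{lem:ranktwo}, in which the representation does not depend on $T$.

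For the first two rows take $V=\R^{p,q}$ and $V=\R^{4,3}$ respectively. In both cases $X$ is the set of all isotropic lines. The non-zero weights $\pm\lambda_1,\ldots,\pm\lambda_s$ have one-dimensional weight spaces, on which $T$ acts trivially. The zero weight space $V_0$ is non-zero, and $B$ is positive definite on it. Choose weight vectors $e_{\pm i}$ with $B(e_i,e_{-i})=1$ and a vector $u\in V_0$ with $B(u,u)=2s$. Then $x=u+\sum_i(e_i-e_{-i})$ is isotropic. For $a=m\exp H\in TA$ we get
\[
B(x,ax)=B(u,mu)-2\sum_{i=1}^s\cosh\lambda_i(H)\leq2s-\|a\| .
\]
So $B(x,cx)\leq-1$ for all $c\in\partial(TA)$, which gives \eqref{eq:goal}. This is the negativity condition familiar from pseudo-Riemannian hyperbolic geometry \cite{DGK1}.

Part (1) follows by applying Lemma~\ref{lem:main} to one subgroup and conjugating the result by $\delta_1^{-1}$. For part (2), note that $\Gamma$ has only countably many flat subgroups, and apply Lemma~\ref{lem:main} to suitable finite-index subgroups of all of them.
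\end{proof}

For the other two theorems we use a standard consequence of the theory of Cayley transforms \cite{Su}, \cite[Ch.~VI]{Kn}. Let $\fg=\fk\oplus\fp$ be a Cartan decomposition and $\mathfrak h$ a maximally compact Cartan subalgebra compatible with it. Then there are pairwise strongly orthogonal non-compact imaginary roots $\nu_1,\ldots,\nu_m$ such that
\begin{equation}\label{eq:cayley}
(\mathfrak h\cap\fp)\oplus\bigoplus_{i=1}^m\R(e_{\nu_i}+e_{-\nu_i})
\end{equation}
is a maximal abelian subspace of $\fp$. Here the $e_\nu$ belong to a Chevalley basis adapted to the compact form $\fk\oplus i\fp$. If $\mathfrak h\subset\fk$, then $m$ is the real rank.

\begin{proof}[Proof of Theorem~\ref{thm:alllattices}]
We may assume that $G$ is adjoint. By Margulis' arithmeticity theorem \cite{Ma}, there are a number field $K$, an archimedean place $v$ and an absolutely almost simple simply connected $K$-group $\bG$ with the following properties. The group $\bG(K_v)$ is a finite cover of $G$, the group $\bG$ is compact at all other archimedean places, and $\Gamma$ is commensurable with the image of $\bG(\mathcal O_K)$. We construct a flat subgroup to which Lemma~\ref{lem:countable} applies with $k=K_v$.

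The first step is classical (see \cite{We} and \cite[Ch.~6]{PR}): $\bG$ has a maximal torus on whose characters the Galois group acts by signs. We recall the argument. The Dynkin diagram has no symmetries, so $\bG$ is an inner form of a split group whose centre has order at most two. Its class therefore has an image of order at most two in the Brauer group of $K$. Choose a totally imaginary quadratic extension $E/K$ that kills this image. Simply connected semisimple groups over $E$ have trivial $H^1$ \cite[Thm.~6.6]{PR}, so $\bG$ splits over $E$.

Let $\sigma$ generate $\mathrm{Gal}(E/K)$. The Weil restriction to $K$ of the flag variety of $\bG_E$ is a rational variety. Hence some Borel subgroup $\mathbf B$ over $E$ is opposite to $\sigma\mathbf B$. Then $\mathbf T=\mathbf B\cap\sigma\mathbf B$ is a maximal $K$-torus that splits over $E$, and $\sigma$ exchanges its positive and negative roots. Thus $-\sigma$ is a symmetry of the diagram, which forces $\sigma=-1$ on the characters of $\mathbf T$. For each root $\nu$, the subgroup $\bG_\nu$ generated by the root groups of $\pm\nu$ is therefore defined over $K$. It has the form $\SL_1(D_\nu)$ for a quaternion algebra $D_\nu$ over $K$.

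Next, there are $r$ strongly orthogonal roots $\nu_1,\ldots,\nu_r$ such that each $D_{\nu_i}$ splits at $v$. If $v$ is real, then $\mathbf T(K_v)$ is compact and we take the roots in \eqref{eq:cayley}. If $v$ is complex, then $r=\dim\mathbf T$ and the splitting is automatic. In that case we apply \eqref{eq:cayley} to the split real form, which has a compact Cartan subalgebra because $-1$ lies in the Weyl group. By strong orthogonality, the groups $\bG_{\nu_i}$ commute and form an almost direct product.

By weak approximation, choose a quadratic field extension $K'/K$ that splits at $v$ and does not split at any of the finitely many places where some $D_{\nu_i}$ ramifies. These places include all archimedean places other than $v$. The same field $K'$ then embeds in every $D_{\nu_i}$. This gives a homomorphism with finite kernel from the $r$-th power of the norm-one torus of $K'/K$ to $\bG$. Its image is split over $K_v$, so it is a maximal $K_v$-split torus.

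By Dirichlet's theorem, $K'$ has a unit $\varepsilon$ of infinite order and relative norm one. It has absolute value one at all archimedean places not above $v$. By Kronecker's theorem, $|\varepsilon|>1$ for one of the two embeddings $K'\to K_v$ over $K$. Let $a_i$ be the image of $\varepsilon$ in $\bG_{\nu_i}(K)$. Since $\varepsilon$ is a unit, suitable powers of the $a_i$ map into $\Gamma$, where they generate a flat subgroup. Over $K_v$, each $a_i$ is the value of a cocharacter at $\varepsilon$, so its eigenvalues on $\fg$ are integral powers of $\varepsilon$. Lemmas~\ref{lem:countable} and~\ref{lem:main} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allgroups}]
Again let $G$ be adjoint. We use Borel's cocompact lattices \cite{Bo}. By the description of real forms through Vogan diagrams \cite[Ch.~VI]{Kn}, the Chevalley basis in \eqref{eq:cayley} can be chosen so that the Cartan involution $\theta$ permutes the Chevalley generators up to sign. The intersection of $\fg$ with the $\Q(i)$-span of this basis is then a $\theta$-stable rational form $\fg_\Q=\fk_\Q\oplus\fp_\Q$. We take $\fa$ to be the space \eqref{eq:cayley}. It is spanned by the elements $e_{\nu_i}+e_{-\nu_i}$ and $h-\theta h$, where $h$ runs over the coroots. So it has a basis $H_1,\ldots,H_r\in\fp_\Q$ such that each $\ad H_i$ has integer eigenvalues.

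Put $\omega=2^{1/4}$ and $K=\Q(\sqrt2)$, and let $\sigma$ be the automorphism $\omega\mapsto-\omega$ of $\Q(\omega)$. The fixed set of $\theta\otimes\sigma$ in $\fg_\Q\otimes\Q(\omega)$ is
\[
\fg'=K\fk_\Q\oplus\omega K\fp_\Q .
\]
This is a $K$-form of $\fg$, and at the second real place of $K$ it becomes the compact form. The $\mathcal O_K$-points of $\Aut(\fg')$ that lie in $G$ therefore form a cocompact lattice $\Gamma$.

Let $\varepsilon=(\omega+1)/(\omega-1)>1$. It is a unit because $\omega^2-1$ is one, and $\sigma(\varepsilon)=\varepsilon^{-1}$. The elements $a_i=\exp((\log\varepsilon)H_i)$ generate a lattice of $A$. On the $n$-eigenspace of $\ad H_i$, which is defined over $\Q$, the element $a_i$ acts by $\varepsilon^n$. Since $\theta$ exchanges the eigenspaces for $n$ and $-n$, it follows that $a_i$ commutes with $\theta\otimes\sigma$. So $a_i$ is an automorphism of $\fg'$. Its eigenvalues are units, and hence some power of it lies in $\Gamma$. Lemma~\ref{lem:countable} with $k=\R$ applies to the group generated by these powers, and Lemma~\ref{lem:main} gives the required thin subgroup.
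\end{proof}

\end{document}
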